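\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Poly}{\mathrm{Poly}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}

\title{Polynomial growth and subgroups of $\Out(G)$\\ for hyperbolic groups $G$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a hyperbolic group, possibly with torsion. We show that every subgroup $H$ of $\Out(G)$ contains an element $\phi$ such that the conjugacy classes growing polynomially under $\phi$ are exactly those growing polynomially under all elements of $H$. This extends a theorem of Guerch on free groups. If $H$ is finitely generated, a finite index subgroup of $H$ has a generating set all of whose positive words have this property.
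\end{abstract}

\section{Introduction}

Let $G$ be a word hyperbolic group, and let $\|g\|$ be the minimal word length of a conjugate of $g\in G$. An element $g$ has \emph{polynomial growth} under $\phi\in\Out(G)$ if $\|\phi^k(g)\|$ is bounded by a polynomial in $k\geq 0$. It has \emph{exponential growth} if $\|\phi^k(g)\|\geq c\lambda^k$ for some $c>0$ and $\lambda>1$. We write $\Poly(\phi)$ for the set of elements of polynomial growth and, for $H\leq \Out(G)$, we put $\Poly(H)=\bigcap_{\phi\in H}\Poly(\phi)$. Guerch \cite{Gue} proved that, when $G$ is free of rank at least $3$, this intersection is achieved by a single element of $H$. We prove this for all hyperbolic groups.

\begin{theo}\label{main}
Let $G$ be a hyperbolic group and let $H$ be any subgroup of $\Out(G)$. Then $\Poly(\phi)=\Poly(H)$ for some $\phi\in H$.
\end{theo}

For finitely generated subgroups we obtain a stronger conclusion, which appears to be new even for free groups.

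\begin{theo}\label{thick}
Let $G$ be a hyperbolic group and let $H\leq\Out(G)$ be finitely generated. There is a finite index subgroup $H_0\leq H$ with the following property. For every finite subset $S\subseteq H_0$ there exists $u\in H_0$ such that every element $\phi$ of the semigroup generated by $Su$ satisfies $\Poly(\phi)=\Poly(H)$.
\end{theo}

If $S$ generates $H_0$ and contains $1$, then $Su$ generates $H_0$. So $H_0$ has a finite generating set whose nonempty positive words all satisfy Theorem~\ref{main}.

For surface groups, Theorem~\ref{main} comes from Ivanov's description of subgroups of mapping class groups \cite{Iva}. For free groups, Clay and Uyanik \cite{CU} treated the case $\Poly(H)=\{1\}$, building on work of Handel--Mosher \cite{HM} and Guirardel--Horbez \cite{GH22}. Guerch obtained the general case from north-south dynamics on spaces of relative currents. Beyond these groups, the results we know of concern a single automorphism. The polynomial subgroups found by Levitt \cite{Lev} in free groups were extended to torsion-free hyperbolic groups by Dahmani--Krishna \cite{DK}, and the possible growth types were determined by Coulbois--Hilion--Horbez--Levitt \cite{CHHL}. We do not assume that $G$ is virtually torsion-free. By \cite{KW} and the recent preprint \cite{OAI}, that would be a real restriction.

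Two examples show the limits of these statements. Let $\mathrm{SL}_2(\ZZ)$ act by conjugation on the group $\ZZ^3$ of traceless integer matrices, with image $H$. A matrix $A\neq\pm I$ fixes $2A-\mathrm{tr}(A)I$, so $\Poly(\phi)\neq 0$ for all $\phi\in H$. If $A$ is hyperbolic, only rational multiples of this vector grow polynomially, so $\Poly(H)=0$. Thus Theorem~\ref{main} fails for $\ZZ^3$, and for the toral relatively hyperbolic group $\ZZ^3*\ZZ$. Next, let $H\leq\Out(F_2)=\mathrm{GL}_2(\ZZ)$ be generated by $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ and $t=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. For every $u\in H$, one of $u$ and $tu$ has finite order. So one cannot always take $H_0=H$ in Theorem~\ref{thick}.

We now outline the proof, which uses neither currents nor the results of \cite{Gue}. We look for a \emph{layer}: a relatively hyperbolic structure on $G$, virtually preserved by $H$, on which many semigroups of $H$ flare. Flaring is in the spirit of Bestvina--Feighn \cite{BF}, but we express it by a Lyapunov function, as in hyperbolic dynamics \cite{Lew}. As in \cite{CU,Gue}, there are two cases. For an irreducible action on a surface or on a free product, a layer comes from a ping-pong argument modelled on \cite{BFH} (Section~\ref{Sirr}). If $H$ preserves a splitting, we extend a layer from a vertex group to $G$ (Section~\ref{Ssplit}). This is the main step. The incident edges become marked points of the layer. We identify two points when their distance stays bounded under $H$; such pairs play the role of the twinned subgroups of \cite{DL}. We then find one word which pulls all remaining pairs apart, after which the Lyapunov functions can be added along the splitting. Finally, we repeat the construction in the peripheral subgroups. The first $\ell^2$-Betti number drops at each step, as in Linnell's accessibility theorem \cite{Lin}. This ends the process, and also handles infinitely generated subgroups.

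The proof has the following consequences. The second extends the alternative of Clay and Uyanik to finitely generated subgroups of $\Out(G)$. An outer automorphism is \emph{atoroidal} if none of its positive powers fixes the conjugacy class of an element of infinite order.

\begin{theo}[Corollaries \ref{structure} and \ref{ator}]
Let $G$ be a hyperbolic group and let $H\leq \Out(G)$.
\begin{enumerate}
\item There is a finite almost malnormal family of quasiconvex subgroups such that $\Poly(H)$ is the union of their conjugates and of the set of torsion elements. Some $\phi\in H$ makes all other elements grow exponentially.
\item If $H$ is finitely generated, then either $H$ virtually fixes the conjugacy class of an element of infinite order, or $H$ contains an atoroidal element.
\end{enumerate}
\end{theo}

We do not prove that a random element of $H_0$ satisfies Theorem~\ref{main}. Nor do we bound the word length of $\phi$ independently of the generating set, as Mangahas \cite{Man} did for mapping class groups.

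\section{Preliminaries}

\subsection{Extensions and polynomial growth}

Throughout, $\Gamma$ is a finitely generated free group. A \emph{$\Gamma$-group} is a hyperbolic group $G$ with an exact sequence $1\to G\to E\to\Gamma\to 1$, which necessarily splits. A conjugacy class of $G$ is \emph{periodic} if its $\Gamma$-orbit is finite. To \emph{shrink} is to replace $\Gamma$ by a finite index subgroup and $E$ by its preimage. If $E$ acts on a set with finitely many $G$-orbits, then after shrinking every stabilizer $E_x$ maps onto $\Gamma$. So $G_x$ is a $\Gamma$-group whenever it is hyperbolic.

A group is \emph{elementary} if it is finite or two-ended. Trees are simplicial unless called $\RR$-trees, and we subdivide them to avoid inversions. An \emph{$E$-tree} is a tree with an action of $E$ and finitely many $G$-orbits of edges. Vertex and edge groups are stabilizers in $G$. If the edge groups are elementary, the vertex groups are quasiconvex \cite[Proposition~1.2]{Bow98}.

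A $\Gamma$-group $G$ is \emph{polynomial} if, for all $\Phi\in E$ and $g\in G$, the word length of $\Phi^kg\Phi^{-k}$ is bounded by a polynomial in $k\geq0$. This is unaffected by shrinking. It holds if $\Gamma$ has finite image in $\Out(G)$, in particular if $G$ is elementary.

\begin{lem}\label{polytree}
If the vertex groups of some $E$-tree are polynomial, then so is $G$.
\end{lem}

\begin{proof}
Shrink so that all edge stabilizers in $E$ map onto $\Gamma$, and fix $\gamma\in\Gamma$. Call two lifts $\Phi,\Psi$ of $\gamma$ \emph{close} if the length of $\Phi^k\Psi^{-k}\in G$ is polynomially bounded. This is an equivalence relation. If $\Phi=h\Psi$, then
\[\Phi^k\Psi^{-k}=h\,(\Psi h\Psi^{-1})\cdots(\Psi^{k-1}h\Psi^{1-k}).\]
So two lifts fixing the same vertex are close. Every edge is fixed by a lift, so all lifts fixing some vertex are close to each other. If $\Psi$ is such a lift and $g\in G$, then $\Psi$ is close to $g\Psi g^{-1}$, which says that $\Psi^kg\Psi^{-k}$ has polynomially bounded length. By the displayed formula, every lift $\Phi$ is then close to $\Psi$, and the same bound follows for $\Phi^kg\Phi^{-k}$.
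\end{proof}

For $S\subseteq\Gamma$, let $S^+$ be the semigroup generated by $S$. We need a semigroup version of B.~H.~Neumann's lemma. Its proof is the usual stationary measure argument, as in \cite{GH22}.

\begin{lem}\label{neumann}
Let $S\subseteq\Gamma$ be finite and nonempty, and let $\langle S\rangle$ act on a set with no finite orbit. If $A$ and $B$ are finite subsets, then $wA\cap B=\varnothing$ for some $w\in S^+$.
\end{lem}

\begin{proof}
Suppose not. The function
\[m_n=\frac1n\sum_{k=1}^n|S|^{-k}\sum_{s_1,\dots,s_k\in S}\mathbf 1_{s_k\cdots s_1A}\]
has total mass $|A|$, and mass at least $1$ on $B$. A pointwise subsequential limit $m$ is nonzero and summable, and $m(z)$ is the average of the $m(s^{-1}z)$ for $s\in S$. The set where $m$ is maximal is then finite and $\langle S\rangle$-invariant, a contradiction.
\end{proof}

\subsection{Splittings and the first $\ell^2$-Betti number}

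A nonelementary group is of \emph{surface type} if it acts properly, cocompactly and isometrically on a closed convex subset $\widetilde\Sigma\subseteq\mathbb H^2$ with geodesic, possibly empty, boundary. Its \emph{boundary subgroups} are the stabilizers of the boundary lines. Its finitely generated nonelementary subgroups are again of surface type.

All groups below are subgroups of one hyperbolic group. Let $M$ be a common multiple of the orders of its finite subgroups. Let $b(K)$ be the first $\ell^2$-Betti number of $K$; see \cite{Luc}. It is finite and nonnegative if $K$ is finitely generated, and zero if $K$ is elementary. If $K$ is of surface type, then $b(K)=-\chi(K)\geq 1/M$. If an infinite group $K$ acts cocompactly on a tree with elementary edge groups, the Mayer--Vietoris sequence gives
\begin{equation}\label{MV}
b(K)=\sum_w b(K_w)+\Delta,\qquad \Delta=\sum_e\frac1{|K_e|}-\sum_w\frac1{|K_w|}.
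\end{equation}
The sums run over orbits of vertices and edges, and $1/\infty=0$. For a conjugation invariant family $\cP$ of subgroups, $b(\cP)$ denotes the sum of $b$ over its conjugacy classes.

\begin{lem}\label{drop}
Let $G$ act on a tree $T$ with elementary edge groups, and let $V$ be an invariant set of vertices. Assume that distinct points of $V$ have finite common stabilizer, and that the other vertex groups are finite or of surface type. Let $K\leq G$ be finitely generated and nonelementary, and fix no point of $V$. Then the groups $K_v$ are finitely generated, and
\[\sum_{v\in K\backslash V}b(K_v)\leq b(K)-\frac1M.\]
\end{lem}

\begin{proof}
Let $T_K$ be a minimal $K$-invariant subtree. It is cocompact, its vertex groups are finitely generated, and vertices outside it have elementary stabilizers in $K$. We apply \eqref{MV} to $T_K$.

Suppose first that some edge of $T_K$ has finite stabilizer. As $\Delta\in\frac1M\ZZ$, it suffices to show that $\Delta>0$. Collapse the edges with infinite stabilizer. Then, as long as possible, collapse an orbit of edges $e$ whose endpoints lie in distinct orbits and one of which has stabilizer $K_e$. This does not change $\Delta$, and leaves a graph of groups with at least one edge. Assign each vertex $w$ to an incident edge $e$, and subtract $1/|K_w|$ from $1/|K_e|$. Since $[K_w:K_e]\geq2$ unless $e$ is a loop, the remainder at $e$ is nonnegative. It vanishes only if all endpoints of $e$ are assigned to $e$, and either both indices are $2$ or $e$ is a loop of index $1$. If all remainders vanish, there is thus only one edge and $K$ is two-ended. So $\Delta>0$.

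Suppose now that all edge groups of $T_K$ are infinite. Then $\Delta=0$, and it suffices to find a vertex $w\notin V$ of $T_K$ with $K_w$ nonelementary. If there is none, the edge groups at any vertex outside $V$ are commensurable. So a segment of $T_K$ whose interior avoids $V$ has infinite stabilizer, and $T_K$ contains at most one point of $V$. It contains none, since $K$ would fix that point. Then $K$ commensurates a two-ended subgroup and is elementary, a contradiction.
\end{proof}

The group $G$ is \emph{one-ended relative to} a family $\cC$ of subgroups if it has no nontrivial splitting over a finite group in which the members of $\cC$ are elliptic. For deformation spaces and JSJ decompositions we refer to \cite{GL15,GL17}.

\begin{lem}\label{finitefam}
If a nonelementary hyperbolic group $G$ is one-ended relative to a family $\cC$ of infinite cyclic subgroups, then it is one-ended relative to a finite subfamily.
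\end{lem}

\begin{proof}
Enumerate $\cC$. Let $T_i$ be a minimal Stallings--Dunwoody tree relative to the first $i$ members, and let $\cP_i$ be its family of infinite vertex groups. Each member of $\cP_i$ lies in a unique member of $\cP_{i+1}$. A nonelementary member of $\cP_{i+1}$ that is not in $\cP_i$ fixes no vertex of $T_i$. By Lemma~\ref{drop}, $b(\cP_i)\leq b(\cP_{i+1})\leq b(G)$, and the first inequality has a gap of $1/M$ if such a member exists.

So the nonelementary members are eventually constant. From then on, distinct two-ended members of $\cP_i$ have finite index in distinct members of $\cP_{i+1}$. By accessibility the number of conjugacy classes in $\cP_i$ is bounded, so it is eventually constant too. Then $T_i$ and $T_{i+1}$ have the same elliptic subgroups. Hence, for $i$ large, all of $\cC$ is elliptic in $T_i$, and $T_i$ is a point.
\end{proof}

\subsection{Hyperbolic sets}

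A graph is \emph{fine} if each edge lies in finitely many circuits of any given length. Following Bowditch, a \emph{hyperbolic $G$-set} $V$ is the vertex set of a connected, fine, hyperbolic simple graph on which $G$ acts cocompactly with finite edge stabilizers. Let $d$ be the graph metric, $\tau$ the stable translation length, and $V_\infty$ the set of points with infinite stabilizer. For hyperbolic $G$ we use the following standard facts; see \cite[\S\S2, 4, 6, 7]{Bow12} and \cite[Theorem~4.25, Lemma~5.4]{Osi}.

\begin{itemize}
\item[(H1)] Every connected $G$-invariant graph on $V$ with finitely many orbits of edges is fine and hyperbolic, and all such graphs give bi-Lipschitz equivalent metrics. Adding or removing finitely many orbits with finite stabilizers gives a hyperbolic $G$-set, if it is nonempty, and the inclusion is a quasi-isometry.
\item[(H2)] Point stabilizers are quasiconvex, and distinct points have finite common stabilizer. Conversely, the cosets of a finite almost malnormal family of quasiconvex subgroups, together with one free orbit, form a hyperbolic $G$-set.
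\item[(H3)] An infinite subgroup without loxodromic elements fixes a unique point of $V_\infty$. There is $\tau_0>0$ with $\tau(g)\geq\tau_0$ for all loxodromic $g\in G$.
\end{itemize}

A \emph{hyperbolic $E$-set} is a hyperbolic $G$-set with an action of $E$ extending that of $G$. The group $E$ need not preserve the graph, but it acts by bi-Lipschitz maps by (H1). The group $\Gamma$ acts on the set $\cD=G\backslash(V\times V)$. We call its elements \emph{pairs}, and write $|a|=d(x,y)$ for $a=[x,y]$. A pair $[x,p]$ is \emph{cuspidal} if $p\in V_\infty$ and $p\neq x$.

\begin{lem}\label{compact}
Let $(a_n)$ be a sequence of distinct pairs of bounded length. After passing to a subsequence, there is a cuspidal pair $a$ such that, for each $\gamma\in\Gamma$, we have $|\gamma a|\leq|\gamma a_n|$ for all large $n$.
\end{lem}

\begin{proof}
Let $\mathcal G$ be the graph. Up to a subsequence, $a_n=[x,y_n]$, where the geodesics $c_n$ from $x$ to $y_n$ have the same first edge. Up to a further subsequence, they share an initial segment from $x$ to a point $p\neq x$, and then leave $p$ by pairwise distinct edges. So $p\in V_\infty$. Put $a=[x,p]$.

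Let $\Phi\in E$ lift $\gamma$, and let $c'_n$ be a geodesic from $x$ to $y_n$ in the graph $\Phi^{-1}\mathcal G$. Its length is bounded. If $c'_n$ avoids $p$, then $c_n\cup c'_n$ contains a circuit of bounded length through both edges of $c_n$ at $p$. Since $\mathcal G\cup\Phi^{-1}\mathcal G$ is fine, this happens for only finitely many $n$. So $c'_n$ contains $p$ for $n$ large, and $d(\Phi x,\Phi p)\leq d(\Phi x,\Phi y_n)$.
\end{proof}

\subsection{Flaring and layers}

Let $V$ be a hyperbolic $E$-set. A function on $\cD$ is \emph{Lipschitz} if its lift to $V\times V$ is.

\begin{defi}
A finite nonempty set $S\subseteq\Gamma$ \emph{flares} on $V$ if there are an integer $L\geq0$ and a Lipschitz function $F\colon\cD\to\RR$, vanishing on the diagonal, such that
\[F(sa)-F(a)\geq\max(|a|-L,\,0)\qquad\text{for all } s\in S,\ a\in\cD.\]
It flares \emph{strictly} if one can take $L=0$.
\end{defi}

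If $S$ flares, then so does every finite nonempty subset of $S^+$, with the same $F$ and $L$.

\begin{lem}\label{trunc}
Suppose that a Lipschitz function $F$ satisfies $F(sa)-F(a)\geq c|a|-C$ for all $s\in S$ and $a\in\cD$, where $c,C>0$. Then $S$ flares. Moreover, whether $S$ flares on $V$ depends only on the $E$-set $V_\infty$.
\end{lem}

\begin{proof}
Rescale so that $c=1$. Let $B$ bound $|F(a)|$ and $|F(sa)|$ for $s\in S$ and $|a|\leq C$, and put $\theta(t)=\operatorname{sign}(t)\max(|t|-B,0)$. If $|a|\leq C$, then $\theta F(sa)=\theta F(a)=0$. Otherwise $F(sa)\geq F(a)$. So $\theta F(sa)-\theta F(a)$ is always nonnegative, and it is at least $|a|-C-2B$.

For the last assertion it suffices to consider $V\subseteq V'$ with $V'_\infty=V_\infty$. We may restrict $F$ from $V'$ to $V$. In the other direction, $F$ has a $G$-invariant Lipschitz extension to $V'\times V'$, by McShane's formula. In both cases the first assertion applies, by (H1).
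\end{proof}

In particular, if $\{\phi\}$ flares, then so does $\{\phi^{-1}\}$, as one sees by using $-F$.

\begin{lem}\label{growth}
Suppose that $\{\phi\}$ flares on $V$, and let $\Phi\in E$ lift $\phi$. If $g\in G$ is loxodromic, then $\tau(\Phi^kg\Phi^{-k})\geq c\lambda^k$ for all $k\geq 0$ and some $c>0$, $\lambda>1$. In particular, the conjugacy class of $g$ is not periodic.
\end{lem}

\begin{proof}
Put $\overline F(g)=\limsup_n F([x,g^nx])/n$. This does not depend on $x$, and $|\overline F|\leq A\tau$ for some constant $A$. The elements $g_k=\Phi^kg\Phi^{-k}$ are loxodromic, and flaring gives $\overline F(g_{k+1})\geq\overline F(g_k)+\tau(g_k)$. As $\tau(g_k)\geq\tau_0$, eventually $\overline F(g_k)>0$. From then on $\overline F(g_{k+1})\geq(1+1/A)\overline F(g_k)$.
\end{proof}

For $\psi\in\Gamma$, call a finite set $S\subseteq\Gamma$ \emph{$\psi$-large} if $SS^{-1}$ contains a positive power of $\psi$ and generates a finite index subgroup of $\Gamma$. If $S$ is $\psi$-large, then so is $Su$ for every $u\in\Gamma$.

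\begin{defi}
A \emph{layer} of a $\Gamma$-group $G$ is an unbounded hyperbolic $E$-set $V$ with the following two properties.
\begin{itemize}
\item[(L1)] There is $\psi\in\Gamma$ such that, for every $\psi$-large set $S$, the set $Su$ flares on $V$ for some $u\in S^+$.
\item[(L2)] The $G$-set $V$ is an invariant set of vertices of a $G$-tree with elementary edge groups, whose other vertex groups are finite or of surface type.
\end{itemize}
\end{defi}

The tree in (L2) is not required to be minimal or $E$-invariant. A layer remains a layer after shrinking, on replacing $\psi$ by a power. Being a layer depends only on the $E$-set $V_\infty$. For (L1) this is Lemma~\ref{trunc}. For (L2), a point with finite stabilizer can be added by joining it to a vertex fixed by that stabilizer.

\section{Irreducible actions on surfaces and free products}\label{Sirr}

Both constructions of layers in this section rest on the following criterion.

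\begin{prop}\label{pingpong}
Let $V$ be a hyperbolic $E$-set. Let $\Gamma$ act isometrically on a geodesic $\delta$-hyperbolic space $X$, with a loxodromic element. Suppose that for each loxodromic $\phi\in\Gamma$, with attracting and repelling points $\xi^+,\xi^-\in\partial X$, there are Lipschitz functions $\ell^\pm\colon\cD\to[0,\infty)$ and numbers $\lambda_\pm>1$ such that:
\begin{itemize}
\item[(i)] the functions $\ell^+\circ\phi-\lambda_+\ell^+$ and $\ell^-\circ\phi^{-1}-\lambda_-\ell^-$ are bounded;
\item[(ii)] if $f\in\Gamma$ and $f\xi^+\neq\xi^-$, there are $c,C>0$ with $\ell^-(a)+\ell^+(fa)\geq c|a|-C$ for all $a\in\cD$.
\end{itemize}
Then (L1) holds after shrinking.
\end{prop}

\begin{proof}
After shrinking, $\Gamma$ either fixes a point of $\partial X$ or has no finite orbit there. By \cite[Theorem~1.4]{BrF}, there is a constant $\kappa$, depending only on $\delta$, such that $S\cup S^2$ contains a loxodromic element whenever $S$ is finite and $\inf_x\max_{s\in S}d_X(x,sx)>\kappa$. Choose $\psi$ with stable translation length greater than $2\kappa$, and let $S$ be $\psi$-large. Since
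\[d_X(x,s_1s_2^{-1}x)\leq d_X(x,s_1x)+d_X(x,s_2x),\]
the semigroup $S^+$ contains a loxodromic element $\phi$.

There is $w\in S^+$ with $f\xi^+\neq\xi^-$ for all $f\in Sw$. Indeed, if $\Gamma$ fixes a boundary point, that point is $\xi^+$ or $\xi^-$, and any $w$ works. Otherwise we apply Lemma~\ref{neumann} to $\{\xi^+\}$ and $S^{-1}\xi^-$.

Put $F(a)=\ell^+(\phi^ka)-\ell^-(\phi^ka)$. For $f\in Sw$ and $a'=\phi^{2k}a$, condition (i) gives
\[F(f\phi^{2k}a)-F(a)=\lambda_+^k\ell^+(fa')+\lambda_-^k\ell^-(a')-\lambda_-^{-k}\ell^-(fa')-\lambda_+^{-k}\ell^+(a')+O_k(1).\]
By (ii), for $k$ large this is at least $|a'|-O_k(1)$. Since $\phi^{2k}$ is bi-Lipschitz, Lemma~\ref{trunc} shows that $Sw\phi^{2k}$ flares.
\end{proof}

Let $G$ be a $\Gamma$-group of surface type whose boundary subgroups are permuted by $E$. Its image $\overline G$ in $\mathrm{Isom}(\mathbb H^2)$ is the quotient by its maximal finite normal subgroup, so $E$ acts on $\overline G$. Choose an $E$-invariant torsion-free finite index subgroup $\pi\leq\overline G$ such that $\Sigma=\widetilde\Sigma/\pi$ is orientable. The Dehn--Nielsen--Baer theorem gives a homomorphism $\rho\colon E\to\mathrm{Mod}^\pm(\Sigma)$, and $\rho(G)$ is the finite group of deck transformations. A \emph{multicurve} is a nonempty system of disjoint, pairwise nonisotopic, essential, nonperipheral simple closed curves.

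\begin{prop}\label{surface}
If $\rho(E)$ preserves no multicurve, then either $\Gamma$ has finite image in $\Out(G)$, or $G$ has a layer after shrinking.
\end{prop}

\begin{proof}
An automorphism of $\overline G$ that is trivial on $\pi$ is trivial, and only finitely many automorphisms of $G$ are trivial on $\overline G$. So if $\rho(E)$ is finite, the first alternative holds. Otherwise $\rho(E)$ contains a pseudo-Anosov class \cite{Iva}. Choose a section $\sigma\colon\Gamma\to E$, and shrink so that $\rho\sigma(\Gamma)$ centralizes $\rho(G)$.

Let $V$ be the union of the set of boundary lines and the free $G$-orbit $E/\sigma(\Gamma)$. It is an unbounded hyperbolic $E$-set by (H2). Joining one vertex fixed by $G$ to all points of $V$ gives a tree as in (L2).

Let $\Gamma$ act through $\rho\sigma$ on the curve graph $X$ of $\Sigma$. This graph is hyperbolic, and the loxodromic classes are the pseudo-Anosov ones \cite{MM}. Let $\phi$ be loxodromic, with attracting and repelling measured laminations $\Lambda^+$ and $\Lambda^-$. These are $\rho(G)$-invariant, so $G$ acts on their dual $\RR$-trees, with elliptic boundary subgroups. Map $V$ equivariantly to both trees. Let $\ell^+$ and $\ell^-$ be the distances measured in the trees dual to $\Lambda^-$ and $\Lambda^+$ respectively. Condition (i) holds, since $\phi$ acts on the trees by homotheties and any two equivariant maps from $V$ to a tree are at bounded distance.

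If $f\xi^+\neq\xi^-$, the minimal filling laminations $\Lambda^+$ and $f^{-1}\Lambda^-$ have different supports \cite{Kla}. They are therefore the horizontal and vertical laminations of a singular flat metric on $\Sigma$, with boundary components viewed as punctures \cite{GM}. The completion of its universal cover is equivariantly quasi-isometric to $V$. In this completion, distance is comparable to the sum of the two transverse distances. This gives (ii), and Proposition~\ref{pingpong} applies.
\end{proof}

We turn to free products $\overline G=G_1*\dots*G_p*F_q$ with $\cF=\{[G_1],\dots,[G_p]\}$, and use the terminology of \cite{GH22}. Assume that $\cF$ is \emph{nonsporadic}, that is, $p+q\geq3$ or $(p,q)=(0,2)$. Let $R$ be a Grushko tree. Let $\partial R$ be the set of its ends and its vertices of infinite valence, which is compact in the topology generated by open half-trees. We use the following results of Guirardel and Horbez.

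\begin{itemize}
\item[(a)] \cite[Theorems~2, 4 and 5]{GH22}. The group $\Out(\overline G,\cF)$ acts on a hyperbolic graph $\mathcal Z\mathrm F$, whose loxodromic elements are the fully irreducible atoroidal ones. A finitely generated subgroup contains such an element unless it virtually preserves the conjugacy class of a proper relative free factor or of a nonperipheral element. The boundary of $\mathcal Z\mathrm F$ is the set of equivalence classes of relatively free arational trees, and this identification is equivariant and compatible with limits of Grushko trees.
\item[(b)] \cite[proofs of Theorems~4.1 and 4.2]{GH22}. A loxodromic element $\phi$ has relatively free arational limiting trees $T^\pm$, with $\|\phi^{\pm1}(g)\|_{T^\pm}=\lambda_\pm\|g\|_{T^\pm}$ and $\lambda_\pm>1$. They are limits of rescaled Grushko trees precomposed by $\phi^{\pm k}$. So, by (a), $T^+$ represents $\xi^-$ and $T^-$ represents $\xi^+$.
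\item[(c)] \cite[Theorem~$3'$]{GH19}. The dual lamination $L^2(T)$ is the intersection, over $\varepsilon>0$, of the closures in $\partial R\times\partial R$ minus the diagonal of the sets of pairs of ends of axes of nonperipheral elements $g$ with $\|g\|_T\leq\varepsilon$. Two inequivalent relatively free arational trees have disjoint dual laminations.
\end{itemize}

We also use bounded backtracking for very small trees $T$ (see \cite{Hor}): for an equivariant map $h\colon R\to T$, linear on edges, there is $B$ such that $h([x,y])$ always lies within distance $B$ of $[hx,hy]$.

\begin{prop}\label{freeprod}
Let $G$ be a $\Gamma$-group, let $J\leq G$ be finite and normal in $E$, and let $\cF$ be a nonsporadic free factor system of $\overline G=G/J$ with $\Gamma\to\Out(\overline G,\cF)$. Suppose that no proper relative free factor and no nonperipheral element has a periodic conjugacy class. Then, after shrinking, $G$ has a layer in which the preimages of the infinite groups $G_i$ fix points.
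\end{prop}

\begin{proof}
Let $V$ be the union of the set of vertices of infinite valence of $R$ and a free $G$-orbit $E/\sigma(\Gamma)$, where $\sigma$ is a section. The group $E$ acts on the first set by conjugating stabilizers. By (H1), $V$ is a hyperbolic $E$-set, equivariantly quasi-isometric to $R$. The tree $R$, with pendant edges added, gives (L2).

We apply Proposition~\ref{pingpong} with $X=\mathcal Z\mathrm F$. Define $\ell^\pm$ by equivariant maps $V\to R\to T^\pm$. Then (i) follows from (b). If $f\xi^+\neq\xi^-$, the trees $T=T^-$ and $T'=T^+\cdot f$ are inequivalent, so $L^2(T)\cap L^2(T')=\varnothing$. Let $\ell$ and $\ell'$ be the pseudometrics induced on $R$ by equivariant maps to $T$ and $T'$, linear on edges. We must show that $\ell+\ell'\geq c\,d_R-C$ for some $c,C>0$.

Call a segment of $R$ \emph{$\varepsilon$-short for $T$} if it lies in the axis of a nonperipheral element $g$ with $\|g\|_T\leq\varepsilon$.

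\medskip\noindent\textbf{Claim.} For each $\varepsilon>0$ there is $C_\varepsilon$ such that every edge path $[x,y]$ in $R$ is covered by at most $C_\varepsilon(\ell(x,y)+1)$ subsegments, each of which is an edge or is $\varepsilon$-short for $T$. The same holds for $T'$ and $\ell'$.

\medskip
We first prove this for one value $\varepsilon=A$. By bounded backtracking, $\ell(z,z')+\ell(z',z'')\leq\ell(z,z'')+2B$ whenever $z'\in[z,z'']$. Cut $[x,y]$ at each first vertex at $\ell$-distance at least $2B+1$ from the previous cut. This gives at most $\ell(x,y)+1$ pieces $[z,z']$, with $\ell(z,z')$ bounded. The action on $R$ is minimal, irreducible and cocompact. So each piece extends beyond $z'$, by a path of bounded length, to a segment ending with a translate $ge$ of its first oriented edge $e$. The axis of $g$ contains $[z,z']$, and $\|g\|_T\leq\ell(z,gz)$ is at most a constant $A$.

For general $\varepsilon$, take an automorphism $\alpha$ of $\overline G$ preserving $\cF$ which multiplies translation lengths in $T$ by a factor $\lambda\geq A/\varepsilon$. A power of a representative of $\phi^{-1}$ will do, or of $f^{-1}\phi f$ in the case of $T'$. It is induced by a quasi-isometry $\theta$ of $R$, and $\ell(\theta x,\theta y)\leq\lambda\ell(x,y)+O(1)$. Cover $[\theta x,\theta y]$ as above, using the axes of elements $g_i$. Then $[x,y]$ lies in a uniformly bounded neighbourhood of the union of the axes of the $\alpha^{-1}(g_i)$, and $\|\alpha^{-1}(g_i)\|_T\leq\varepsilon$. In a tree, the part of a segment within bounded distance of a line lies in that line, except for boundedly many edges. The claim follows.

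\medskip
Suppose that the required inequality fails. Then there are segments $[x_n,y_n]$, of length tending to infinity, with $(\ell+\ell')(x_n,y_n)=o(d_R(x_n,y_n))$. Fix $j\geq 1$. By the claim, for $n$ large some edge of $[x_n,y_n]$ is the centre of a subsegment of length $2j+1$ which is $(1/j)$-short for both trees. After translating and passing to a subsequence in $j$, the central edge is a fixed edge $e$. We obtain elements $g_j,g'_j$ with $\|g_j\|_T\leq1/j$ and $\|g'_j\|_{T'}\leq1/j$, whose axes agree for $j$ edges on each side of $e$. Along a subsequence, the ends of the two axes converge in $\partial R$ to the same two points, which lie on opposite sides of $e$. This is a leaf of $L^2(T)\cap L^2(T')$, a contradiction.
\end{proof}

\section{Invariant splittings and marked points}\label{Ssplit}

We now extend layers from a vertex group to the whole group. The first two lemmas turn flaring into strict flaring. Call a hyperbolic $E$-set \emph{reduced} if every pair off the diagonal has an infinite $\Gamma$-orbit.

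\begin{lem}\label{reduce}
Let $V$ be a hyperbolic $E$-set on which some set flares. There is an $E$-equivariant map from $V$ onto a reduced hyperbolic $E$-set $W$ which identifies $V_\infty$ with $W_\infty$.
\end{lem}

\begin{proof}
Write $x\sim y$ if $\sup_{\Phi\in E}d(\Phi x,\Phi y)<\infty$. This is an $E$-invariant equivalence relation. Let $K$ be the stabilizer in $G$ of the class of $x$. For $g\in K$, the number $\tau(\Phi g\Phi^{-1})\leq d(\Phi x,\Phi gx)$ is bounded over $\Phi\in E$. By Lemma~\ref{growth}, $K$ contains no loxodromic element.

If $K$ is finite, the class does not meet $V_\infty$. If $K$ is infinite, it fixes a unique point $p(x)\in V_\infty$, by (H3). The map $x\mapsto p(x)$ is $E$-equivariant on its domain, and $V$ has finitely many $G$-orbits, so $d(x,p(x))$ is uniformly bounded. Hence $x\sim p(x)$ and $K=G_{p(x)}$. By (H2), $p(x)$ is the only point of $V_\infty$ in the class.

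Thus $W=V/{\sim}$ satisfies $W_\infty=V_\infty$. By (H1), $W$ is a hyperbolic $E$-set and $V\to W$ is a quasi-isometry. A pair of $W$ with finite orbit therefore lifts to a pair of equivalent points, so it is diagonal.
\end{proof}

\begin{lem}\label{kill}
Let $W$ be a reduced hyperbolic $E$-set. If $S$ flares on $W$ and generates a finite index subgroup of $\Gamma$, then $Su$ flares strictly for some $u\in S^+$.
\end{lem}

\begin{proof}
Let $F$ and $L$ be as in the definition of flaring. For a positive word $u=s_n\cdots s_1$ in $S$, let $\mathcal T(u)$ be the set of off-diagonal pairs $a$ with $|s_k\cdots s_1a|\leq L$ for $0\leq k\leq n$. It suffices to find $u$ with $\mathcal T(u)=\varnothing$. Indeed, let $a$ be off the diagonal and let $s\in S$. As we apply the letters of $su$ to $a$, the function $F$ never decreases. It increases by at least $|a|-L$ at the first letter, and by at least $1$ at some letter. Hence
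\[F(sua)-F(a)\geq\max(|a|-L,1)\geq|a|/(L+1),\]
and $(L+1)F$ shows that $Su$ flares strictly.

\emph{Step 1.} Fix $\phi\in S$, with lift $\Phi$. Let $A^\pm$ be the set of cuspidal pairs $a$ such that $|\phi^{\pm k}a|$ is bounded for $k\geq0$. We show that $A^+$ is finite. The proof for $A^-$ is the same, since $\{\phi^{-1}\}$ flares.

Boundedness of $d(\Phi^kx,\Phi^ky)$ for $k\geq0$ is a $G$-invariant equivalence relation on $W$. By Lemma~\ref{growth}, the stabilizer of a class contains no loxodromic element. If the class contains $p,q\in W_\infty$, its stabilizer contains $G_p$ and $G_q$, so $p=q$ by (H3). Thus for each $x$ there is at most one $p$ with $[x,p]\in A^+$. As $W$ has finitely many $G$-orbits, $A^+$ is finite.

\emph{Step 2.} Since $W$ is reduced, Lemma~\ref{neumann} gives $w\in S^+$ with $wA^-\cap A^+=\varnothing$. We claim that, for some $n$, the set $\mathcal T(\phi^nw\phi^n)$ contains no cuspidal pair. Otherwise there are cuspidal pairs $a_n$ with
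\[|\phi^{-k}a_n|\leq L\quad\text{and}\quad|\phi^kwa_n|\leq L\qquad\text{for }0\leq k\leq n.\]
Either a subsequence is constant, or Lemma~\ref{compact} applies. In both cases some cuspidal pair $a$ satisfies these inequalities for all $k\geq0$. Then $a\in A^-$ and $wa\in A^+$, a contradiction.

\emph{Step 3.} Put $u_1=\phi^nw\phi^n$ for such an $n$. The set $\mathcal T(u_1)$ is finite, since otherwise Lemma~\ref{compact} would produce a cuspidal pair in it. By Lemma~\ref{neumann}, there is $w'\in S^+$ with $w'u_1\mathcal T(u_1)\cap\mathcal T(u_1)=\varnothing$. Then $\mathcal T(u_1w'u_1)=\varnothing$.
\end{proof}

\begin{prop}\label{glue}
Let $Z$ be an $E$-tree, and let $q$ be a vertex whose group $Q=G_q$ is a $\Gamma$-group with a layer $U$. Suppose that the group of each edge at $q$ is finite or fixes a point of $U$. Then $G$ has a layer.
\end{prop}

\begin{proof}
Add to $U$ one new point for each edge at $q$ with finite group. This is again a layer of $Q$. Let $W$ be its reduced quotient from Lemma~\ref{reduce}, which is also a layer. Send an edge at $q$ to the image of its new point if its group is finite, and to the unique fixed point of its group otherwise. This is an $E_q$-equivariant map from the edges at $q$ to $W$.

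Replace the vertices in the orbit $Gq=Eq$ by the copies of $W$ making up $E\times_{E_q}W$. Attach the edges of $Z$ using the above map, and then collapse all these edges. We obtain an $E$-set $V$ covered by copies of $W$. Since $Z$ is a tree, each copy embeds, and the incidence graph between copies and points of $V$ is a tree, on which $E$ acts.

Put the graph of $W$ on each copy, $G$-equivariantly. The resulting graph on $V$ is connected, unbounded and cocompact, with finite edge stabilizers. It consists of copies of one fine hyperbolic graph, glued at cut vertices along a tree, so it is fine and hyperbolic. If we put on each copy the tree given by (L2) for $W$ instead, we obtain a tree satisfying (L2) for $V$.

The path from $x$ to $y$ in the incidence tree crosses successive copies of $W$. Its entry and exit points define pairs $a_1,\dots,a_r\in Q\backslash(W\times W)$, and $a=[x,y]$ has length $\sum_i|a_i|$. Since $E$ acts on the incidence tree, the pairs associated with $\gamma a$ are $\gamma a_1,\dots,\gamma a_r$.

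Let $\psi$ be given by (L1) for $W$, and let $S$ be $\psi$-large. There is $u\in S^+$ such that $Su$ flares on $W$. By Lemma~\ref{kill}, there is $u'\in(Su)^+$ such that $Suu'$ flares strictly on $W$, with some function $F$. Put $F_V(a)=\sum_iF(a_i)$. Moving $x$ or $y$ along an edge changes only the term of the copy containing that edge, where an absent term is read as a diagonal pair. So $F_V$ is Lipschitz. Summing the strict inequalities gives $F_V(sa)-F_V(a)\geq|a|$ for all $s\in Suu'$. Since $uu'\in S^+$, this proves (L1).
\end{proof}

\begin{coro}\label{treecor}
Let $Z$ be an $E$-tree with elementary edge groups. If some vertex group has a layer after shrinking, then so does $G$. If all vertex groups are polynomial, then so is $G$.
\end{coro}

\begin{proof}
The elements of a two-ended edge group have periodic conjugacy classes in the adjacent vertex groups. By Lemma~\ref{growth} and (H3), such an edge group fixes a point in any layer of an adjacent vertex group. So Proposition~\ref{glue} applies. The second assertion is Lemma~\ref{polytree}.
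\end{proof}

\section{Proof of the main theorems and applications}

\begin{prop}\label{dich}
After shrinking, every $\Gamma$-group $G$ is polynomial or has a layer.
\end{prop}

\begin{proof}
We argue by induction on $\lfloor Mb(G)\rfloor$, and may assume that $G$ is nonelementary. Let $\cC$ be the family of infinite cyclic subgroups generated by elements with periodic conjugacy class. It is $E$-invariant and unaffected by shrinking.

\medskip\noindent\textbf{Case 1.} \emph{$G$ is one-ended relative to $\cC$.}

By Lemma~\ref{finitefam}, $G$ is one-ended relative to finitely many members of $\cC$, hence relative to the maximal two-ended subgroups containing them. It is hyperbolic relative to the latter, and after shrinking $\Gamma$ preserves their conjugacy classes. By \cite[\S3.3 and \S4.1]{GL15}, the canonical relative JSJ tree is an $E$-tree with two-ended edge groups, and each vertex $v$ is of one of two kinds. Either $E_v$ has finite image in $\Out(G_v)$, or $G_v$ is of surface type and $E_v$ permutes its boundary subgroups. By Corollary~\ref{treecor}, it suffices to treat a group of the second kind, which we rename $G$.

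With the notation of Proposition~\ref{surface}, choose a maximal $\rho(E)$-invariant multicurve, or the empty set if there is none. Its lift to $\widetilde\Sigma$ is dual to an $E$-tree with two-ended edge groups. The groups of the complementary regions are of surface type. By maximality, the stabilizer of a complementary subsurface preserves no multicurve in it. Proposition~\ref{surface} and Corollary~\ref{treecor} conclude this case.

\medskip\noindent\textbf{Case 2.} \emph{After shrinking, there is an $E$-tree with finite edge groups in which $G$ fixes no point.}

By Lemma~\ref{drop}, each vertex group satisfies $b(G_v)\leq b(G)-1/M$. We conclude by induction and Corollary~\ref{treecor}.

\medskip\noindent\textbf{Case 3.} \emph{Neither of the above holds.}

We use a tree of cylinders, as in \cite[\S7]{GL15}. Let $k$ be the least order of a finite group over which $G$ splits relative to $\cC$. Let $T$ be a minimal JSJ tree over subgroups of order at most $k$, relative to $\cC$. It is nontrivial, its deformation space is $E$-invariant, and all its edge groups have order $k$.

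A \emph{cylinder} is the subtree formed by all edges with a given stabilizer. The tree of cylinders $Z$ has a vertex for each cylinder $Y$, a vertex for each point $x$ of $T$ lying in several cylinders, and an edge for each inclusion $x\in Y$. It is minimal and depends only on the deformation space of $T$ \cite[Theorem~1]{GL11}, so it is an $E$-tree. All its edge groups are infinite, for otherwise collapsing the edges with infinite group would put us in Case~2.

Fix a cylinder $Y$, whose edges have stabilizer $J$. Its stabilizer $Q$ is the normalizer of $J$, so it is quasiconvex. After shrinking, $Q$ is a $\Gamma$-group and $J$ is normal in $E_Y$. The group $\overline Q=Q/J$ acts cocompactly on $Y$ with trivial edge stabilizers. It fixes no vertex $y$ of $Y$. Otherwise a vertex $x$ of $Y$ farthest from $y$ would be a leaf of $Y$ with $Q_x=J$. By minimality of $T$ it would lie in another cylinder, giving an edge of $Z$ with finite group.

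So the nontrivial vertex stabilizers of $Y$ in $\overline Q$ form a proper free factor system $\cF_0$. It is $\Gamma$-invariant, because $E$ preserves the set of elliptic subgroups of $T$. Let $\cF\geq\cF_0$ be maximal among proper free factor systems with finite $\Gamma$-orbit, and shrink so that $\Gamma$ fixes each of its classes. By maximality, no proper free factor relative to $\cF$ is periodic. A nonperipheral element of $\overline Q$ lifts to an element which is hyperbolic in $T$. Since $T$ is relative to $\cC$, its conjugacy class is not periodic. In particular $\overline Q$ is nonelementary. The group of each edge of $Z$ at $Y$ has infinite peripheral image in $\overline Q$.

Suppose that $\cF$ is sporadic. Then $\overline Q=A*B$ with $\cF=\{[A],[B]\}$, or $\overline Q=A*\ZZ$ with $\cF=\{[A]\}$. The Bass--Serre tree of this one-edge splitting is invariant under all automorphisms preserving $\cF$, so $E_Y$ acts on it. Each edge group of $Z$ at $Y$ fixes a unique vertex in it. We can therefore blow up $Z$ at the orbit of $Y$, $E$-equivariantly, and collapse the old edges. This puts us in Case~2, a contradiction.

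So $\cF$ is nonsporadic. By Proposition~\ref{freeprod}, after shrinking $Q$ has a layer in which the incident edge groups fix points. By Proposition~\ref{glue}, $G$ has a layer.
\end{proof}

Let now $G$ be hyperbolic and let $H\leq\Out(G)$ be finitely generated. Choose a finitely generated free group $\Gamma$ mapping onto $H$, lift this map to $\Aut(G)$, and put $E=G\rtimes\Gamma$. If $G$ is polynomial, we stop. Otherwise we choose a layer $V$, and repeat the process in $G_v$ for one point $v$ in each orbit of $V_\infty$. By (L2) and Lemma~\ref{drop}, $b(G_v)\leq b(G)-1/M$, so the process terminates.

After shrinking finitely many times, we obtain layers $V_1,\dots,V_r$ of quasiconvex subgroups $G_1,\dots,G_r$ of $G$. Let $\cP(H)$ be the set of conjugates of the infinite polynomial groups at which the process stops. It has the following properties.

\begin{itemize}
\item[(P1)] Its members are quasiconvex and form finitely many conjugacy classes. Each is its own normalizer, and distinct members have finite intersection.
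\item[(P2)] An infinite subgroup of $G$ either lies in a member of $\cP(H)$, or contains a conjugate of an element of some $G_i$ which is loxodromic in $V_i$.
\item[(P3)] If $K\leq G$ is finitely generated and nonelementary, and lies in no member of $\cP(H)$, then
\[\sum_{P\in K\backslash\cP(H)}b(K\cap P)\leq b(K)-\frac1M.\]
\end{itemize}

All three follow by induction on the number of steps. For (P1) use (H2), and for (P2) use (H3). For (P3), if $K$ fixes a point $v$ of the first layer, we apply the induction hypothesis in $G_v$. Otherwise we apply Lemma~\ref{drop}, and note that the members of $\cP(H)$ inside $G_v$ contribute at most $b(K_v)$. This last bound follows from the induction hypothesis, and is clear if $K_v$ is elementary or lies in a member.

The next statement contains Theorem~\ref{thick}.

\begin{theo}\label{fg}
Let $H$ be finitely generated, and let $H_0$ be the image in $H$ of the shrunken group $\Gamma$. The set $\Poly(H)$ is the union of the members of $\cP(H)$ and of the set of torsion elements. For every finite $S\subseteq H_0$ there is $u\in H_0$ such that all other elements of $G$ grow exponentially under every $\phi\in(Su)^+$.
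\end{theo}

\begin{proof}
Let $\Omega$ be this union. We have $\Poly(\phi^m)=\Poly(\phi)$ for $m\geq1$, the members of $\cP(H)$ are polynomial, and $G$ has finitely many conjugacy classes of torsion elements. So $\Omega\subseteq\Poly(H)$.

Lift $S$ to $\Gamma$. Enlarge it to contain $1$, a generating set of $\Gamma$, and the elements $\psi_1,\dots,\psi_r$ given by (L1) for the $r$ layers. Then $S$ and all its right translates are $\psi_i$-large for all $i$. Put $S_0=S$, and choose successively $u_i\in S_{i-1}^+$ such that $S_i=S_{i-1}u_i$ flares on $V_i$. Since $S_i\subseteq S_{i-1}^+$, the set $S_r=Su$, where $u=u_1\cdots u_r$, flares on every $V_i$.

Let $\phi\in(Su)^+$ and $g\notin\Omega$. By (P2) applied to $\langle g\rangle$, after conjugating we may assume that $g\in G_i$ is loxodromic in $V_i$. Let $\Phi$ be a lift of $\phi$ in the extension associated with $G_i$. By Lemma~\ref{growth}, the translation length of $\Phi^kg\Phi^{-k}$ in $V_i$ grows exponentially. Hence so does its stable word length in $G_i$, and also in $G$, since $G_i$ is undistorted. Stable word length is at most $\|\cdot\|$, so $g$ grows exponentially under $\phi$. In particular $\Poly(H)=\Omega$.
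\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The group $H$ is countable, so it is an increasing union of finitely generated subgroups $H_m$, $m\geq 1$. Put $\cP_m=\cP(H_m)$. We show that $\cP_m$ is eventually constant.

A member of $\cP_{m+1}$ is contained in $\Poly(H_{m+1})\subseteq\Poly(H_m)$. The loxodromic elements in (P2) for $H_m$ do not belong to $\Poly(H_m)$. So each member of $\cP_{m+1}$ lies in a member of $\cP_m$, which is unique by (P1).

If a nonelementary $K\in\cP_m$ lies in a member of $\cP_{m+1}$, it equals that member, by (P1). Otherwise (P3) for $H_{m+1}$ applies to $K$. Hence $b(\cP_{m+1})\leq b(\cP_m)$, with a gap of $1/M$ unless all nonelementary members of $\cP_m$ belong to $\cP_{m+1}$. So for $m$ large they all do.

For such $m$, let $P\in\cP_{m+1}$ lie in $K\in\cP_m$. If $K$ is nonelementary, then $P=K$ by (P1). If $K$ is two-ended, then $P$ has finite index in $K$, and again $P=K$ by (P1). Thus $\cP_{m+1}\subseteq\cP_m$. As there are finitely many conjugacy classes, the sequence is eventually constant.

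By Theorem~\ref{fg}, $\Poly(H)=\bigcap_m\Poly(H_m)$ equals $\Poly(H_m)$ for $m$ large, and this is $\Poly(\phi)$ for some $\phi\in H_m$.
\end{proof}

Together with (P1) and Theorem~\ref{fg}, this proof gives our first application.

\begin{coro}\label{structure}
Let $G$ be hyperbolic and let $H\leq\Out(G)$. There is a finite almost malnormal family of infinite quasiconvex subgroups such that $\Poly(H)$ is the union of their conjugates and of the set of torsion elements. There is $\phi\in H$ under which every element outside $\Poly(H)$ grows exponentially.\qed
\end{coro}

\begin{coro}\label{ator}
Let $G$ be hyperbolic and let $H\leq\Out(G)$ be finitely generated. Either a finite index subgroup of $H$ fixes the conjugacy class of an element of infinite order, or $H$ contains an atoroidal element.
\end{coro}

\begin{proof}
We first show that an infinite $\Gamma$-group with no periodic class of infinite order has a layer after shrinking. Such a group is nonelementary, and we follow the induction of Proposition~\ref{dich} with $\cC=\varnothing$.

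In Case~1, a two-ended edge group or a finite image in $\Out(G)$ would give a periodic class. So the JSJ tree is a point, there is no invariant multicurve, and Proposition~\ref{surface} gives a layer. In Case~2, suppose that all vertex groups are finite. Then $G$ acts properly and cocompactly on the tree, so there are finitely many conjugacy classes of each translation length, and all classes are periodic. Hence some vertex group is infinite. It has a layer by induction, and so does $G$ by Corollary~\ref{treecor}. Case~3 always gives a layer.

A group with a layer is not polynomial, by (H3) and Lemma~\ref{growth}. So if the first alternative of the corollary fails, $\cP(H)$ is empty. By Theorem~\ref{fg}, some $\phi\in H$ then makes every element of infinite order grow exponentially, and this $\phi$ is atoroidal.
\end{proof}

\end{document}
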